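\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{definition}
\newtheorem*{dei}{Definition}
\newtheorem*{Rq}{\sc Remark}
\newtheorem*{Exs}{Examples}
\newenvironment{proo}{\begin{trivlist}\item{\sc Proof.}}{\hfill$\square$\end{trivlist}}

\newcommand{\ot}{\otimes}
\newcommand{\bt}{\boxtimes}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Nat}{\mathcal{N}at}
\newcommand{\Pl}{\mathcal{P}l}
\newcommand{\Com}{\mathcal{C}om}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RR}{\mathbb{R}}

\title{\bf Bimonoids, natural operations, little cubes and Deligne conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy type of the operad of all natural operations on the deformation complex of a bialgebra, the Gerstenhaber--Schack complex. Over any commutative ring, this operad is quasi-isomorphic to the singular chains of the little $3$-cubes operad. Its cohomology is therefore generated by the cup product and a Lie bracket of degree $-2$, subject to the Poisson relations only. The proof goes through an explicit suboperad spanned by arrangements of rectangles. We then show that this suboperad acts on the Gerstenhaber--Schack complex of every bimonoid in a linear $2$-monoidal category and of every linear bimonad. This proves Deligne's conjecture for all these structures, which include braided bialgebras and bialgebroids.
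\end{abstract}

\maketitle

\section*{Introduction}

Deligne's conjecture, now a theorem (see \cite{MS} for instance), says that chains on the little disks operad act on the Hochschild complex of an associative algebra. It has been refined in two directions. B.~Vallette \cite{V} used Manin products to extend it to algebras over any finitely generated binary non-symmetric Koszul operad. M.~Markl \cite{Ma1} asked for the homotopy type of the operad of \emph{all} natural operations on a deformation complex. For associative algebras, M.~Batanin and M.~Markl \cite{BM1} proved that the answer is the little disks operad, so that Deligne's conjecture accounts for the whole structure.

The article \cite{V} also introduces $2$-monoidal categories and their bimonoids, in order to generalize the bialgebras which Yu.~I.~Manin obtained from his black product. Its results on cohomology operations do not reach these objects, which have operations with several outputs. The deformations of a bialgebra $B$ are governed by the complex
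$$C(B)=\bigoplus_{p,q\ge 1}\Hom(B^{\ot p},B^{\ot q})$$
of M.~Gerstenhaber and S.~D.~Schack \cite{GS}. M.~Kontsevich conjectured that the little $3$-cubes play here the role of the little disks. An $L_\infty$-structure was constructed by Markl \cite{Ma3} and by S.~Merkulov and Vallette \cite{MV}. B.~Shoikhet \cite{Sh1,Sh2} obtained a homotopy $3$-algebra structure for Hopf algebras, using tetramodules. G.~Ginot and S.~Yalin \cite{GY} obtained an $E_3$-structure for pointed conilpotent dg bialgebras in characteristic $0$.

Two questions remain. What are all the natural operations on $C(B)$? Does the conjecture hold for bimonoids in general? We answer both of them. To our knowledge, Markl's problem had not been solved for bialgebras, even rationally.

Our main result is Theorem~\ref{Main}:
\begin{quote}
\emph{Over any commutative ring, the operad $\Nat$ of all natural operations on the Gerstenhaber--Schack complex is quasi-isomorphic to the singular chains of the little $3$-cubes operad.}
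\end{quote}
The same is true when units and counits are allowed (Theorem~\ref{Unital}). So every natural structure on $C(B)$ comes from the little $3$-cubes, in a unique way up to homotopy. In particular, there is no natural cohomology class, no operation of odd degree and no torsion operation (Theorem~\ref{Reduction} and Corollary~\ref{Cohomology}). The operad $\Nat$ itself is very large: there are already infinitely many independent natural maps $B\to B$.

The proof has three steps. A filtration replaces arbitrary cochains by biderivations. An explicit contraction then removes all the operations except those given by certain arrangements of rectangles, which we call \emph{plaids}. Finally, plaids are compared with little cubes.

Plaids can be evaluated without any symmetry. This gives our second result (Theorems~\ref{Bimonad} and~\ref{Bimonoid}):
\begin{quote}
\emph{The Gerstenhaber--Schack complex of a bimonoid in any linear $2$-monoidal category, and that of any linear bimonad, is an algebra over the $E_3$-operad of plaids.}
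\end{quote}
No antipode, conilpotence or exactness is assumed. This statement differs from the duoidal Deligne conjecture of \cite{BM2}, which is about monoids.

Several of our tools have precedents. Plaids are a two-dimensional analogue of the lattice paths which act on Hochschild cochains \cite{BB}, and they are related to the special elements of \cite{Ma2}. The count of paths in a graph is an idea of Kontsevich, used in \cite{Ma2}. Our contraction adds coefficients to the classical fact that a linearized cosimplicial set has no higher cohomology; it replaces the crossed interval groups of \cite{BM1}. The last step uses the complete graph method of C.~Berger \cite{Be}, in the form given in \cite{BFV}, and cells of Fox--Neuwirth type \cite{FN}. We treat the deformation complex, with $p,q\ge1$, and we do not classify the operations which involve an antipode. Appendix~\ref{Normal} gives the normal forms that we need.

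We work over a commutative ring $k$. Differentials have degree $+1$, so chains lie in non-positive degrees. We write $[n]=\{1,\dots,n\}$. The dg operads are taken in arities $n\ge1$. An \emph{$E_3$-operad} is a dg operad related to the singular chains of the little $3$-cubes operad by a zigzag of quasi-isomorphisms of operads.

\tableofcontents

\section{Natural operations}

In this section, we define the operad $\Nat$ and describe it by diagrams. Until Section~\ref{SecUnital}, bialgebras are not assumed to have a unit or a counit, as in \cite{V,Ma3}.

\subsection{The Gerstenhaber--Schack complex}\label{GSdef}

Let $(B,\mu,\Delta)$ be a bialgebra. Denote by $\mu^{(p)}:B^{\ot p}\to B$ and $\Delta^{(q)}:B\to B^{\ot q}$ the iterated product and coproduct, and put $e_{p,q}:=\Delta^{(q)}\mu^{(p)}$. The module $C^{p,q}(B):=\Hom(B^{\ot p},B^{\ot q})$ is placed in degree $p+q$. Its cofaces are
\begin{align*}
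\delta'_0f&=\mu_{B^{\ot q}}(\Delta^{(q)}\ot f), & \delta''_0f&=(\mu^{(p)}\ot f)\Delta_{B^{\ot p}},\\
\delta'_if&=f(\Id^{\ot i-1}\ot\mu\ot\Id^{\ot p-i}), & \delta''_jf&=(\Id^{\ot j-1}\ot\Delta\ot\Id^{\ot q-j})f,\\
\delta'_{p+1}f&=\mu_{B^{\ot q}}(f\ot\Delta^{(q)}), & \delta''_{q+1}f&=(f\ot\mu^{(p)})\Delta_{B^{\ot p}},
\end{align*}
for $i\in[p]$ and $j\in[q]$. The differential of $C(B)$ is $d=d'+(-1)^pd''$, where $d'=\sum(-1)^i\delta'_i$ and $d''=\sum(-1)^j\delta''_j$. Every coface sends $e_{p,q}$ to $e_{p+1,q}$ or to $e_{p,q+1}$.

\subsection{Diagrams}

A \emph{type} consists of pairs of positive integers $(p_b,q_b)$, for $b\in[n]$, and one more such pair $(p,q)$. Add freely to the prop of bialgebras generators $f_b$ with $p_b$ inputs and $q_b$ outputs. A \emph{natural map} of this type is a linear combination of monomials of the resulting prop, with $p$ inputs and $q$ outputs, in which each $f_b$ occurs once. It is a universal formula for a map $\bigotimes_bC^{p_b,q_b}(B)\to C^{p,q}(B)$.

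We draw $f_b$ as a \emph{box} $b$ with $p_b$ \emph{entries} and $q_b$ \emph{exits}. The words \emph{input} and \emph{output} are kept for the $p+q$ external ports. The \emph{sources} are the inputs and the exits. The \emph{targets} are the outputs and the entries.

\begin{dei}[Diagram]
A \emph{diagram} is a finite set of \emph{strands}, each going from a source to a target, with a total order on the strands at each source and at each target. Every source and every target carries at least one strand, and there is no directed cycle through the boxes. Diagrams are taken up to isomorphism.
\end{dei}

A diagram defines a natural map: apply an iterated coproduct at each source and an iterated product at each target. The strands entering a box are totally ordered, first by their entry and then by the order at this entry. So are the strands leaving it. A \emph{path} is a directed sequence of strands, joined through boxes, from an input to an output. Every strand lies on a path. The \emph{shadow} $|\Gamma|$ of a diagram $\Gamma$ is the result of substituting $e_{p_b,q_b}$ for every $f_b$.

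\begin{pro}\label{Basis}
\begin{enumerate}
\item The diagrams of a given type form a basis of the natural maps of this type.
\item The substitution $\Gamma\circ_b\Gamma'$ of a diagram in a box of a diagram is a diagram. Its paths are obtained from those of $\Gamma$ by replacing a passage through $b$, from the entry $r$ to the exit $s$, by any path of $\Gamma'$ from the input $r$ to the output $s$.
\item The strands of $|\Gamma|$ are the paths of $\Gamma$. They are ordered lexicographically, reading forwards at an input and backwards at an output.
\end{enumerate}
\end{pro}

The proof is given in Appendix~\ref{Normal}. Thus diagrams form a colored operad in sets, whose colors are the pairs $(p,q)$. The cofaces are unary operations of this operad.

\subsection{Definition of the operad of natural operations}

The next definition is the one of \cite{Ma1,BM1}, applied to bialgebras.

\begin{dei}[Natural operation]
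A \emph{natural operation} of arity $n$ and degree $m$ is a family of natural maps, one for each type such that $p+q=m+\sum_b(p_b+q_b)$. Natural operations form a complex $\Nat(n)$, with differential $\phi\mapsto d\phi-(-1)^m\phi\,d_{C^{\ot n}}$. Substitution, with the Koszul sign rule, makes $\Nat$ into a dg operad.
\end{dei}

By construction, $\Nat$ acts on $C(B)$ for every $B$. The complex $\Nat(0)$ of natural cochains is defined in the same way.

\section{Plaids}

In this section, we single out a suboperad of $\Nat$ and make it explicit.

\subsection{Definition of plaids}

The diagram $e_{p,q}$ has one strand for each $(i,j)\in[p]\times[q]$. These strands are ordered by $j$ at the input $i$ and by $i$ at the output $j$.

\begin{dei}[Plaid]
A \emph{plaid} is a diagram whose shadow is $e_{p,q}$.
\end{dei}

A plaid has exactly one path $\gamma_{ij}$ from $i$ to $j$. We view $(i,j)$ as a square of a grid with $p$ columns and $q$ rows.

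\begin{pro}\label{Rectangles}
A plaid is equivalent to the following data:
\begin{itemize}
\item for each box $b$, a rectangle $R_b=I_b\times J_b\subset[p]\times[q]$, whose sides are intervals cut into non-empty consecutive parts $I_b^1<\dots<I_b^{p_b}$ and $J_b^1<\dots<J_b^{q_b}$;
\item a strict partial order $\prec$ on the boxes;
\end{itemize}
subject to two conditions:
\begin{enumerate}
\item[(P1)] if $a\prec b$, then $I_a$ lies in one part of $I_b$, and $J_b$ lies in one part of $J_a$;
\item[(P2)] distinct incomparable boxes have disjoint rectangles.
\end{enumerate}
The path $\gamma_{ij}$ crosses the boxes $b$ such that $(i,j)\in R_b$, in increasing order. It uses the entry $r$ and the exit $s$ of $b$ when $(i,j)\in I_b^r\times J_b^s$.
\end{pro}

\begin{proo}
Let $x$ be a box or a strand of a plaid. Let $I_x$ be the set of inputs from which $x$ can be reached, and $J_x$ the set of outputs which can be reached from $x$. Then $\gamma_{ij}$ passes through $x$ if and only if $(i,j)\in I_x\times J_x$. Fix $i\in I_x$. There is only one way from $i$ to $x$, so the paths from $i$ through $x$ form an interval for the lexicographic order. This order is the order of the outputs. Hence $J_x$ is an interval, and $J_b$ is the ordered disjoint union of the $J_x$, where $x$ runs over the strands leaving $b$. Grouping these strands by exits defines the $J_b^s$. The $I_b^r$ are defined dually. Put $a\prec b$ when $b$ can be reached from $a$. If this is done from the exit $s$ to the entry $r$, then $I_a\subset I_b^r$ and $J_b\subset J_a^s$. This is (P1). Two boxes whose rectangles meet lie on a common path, which gives (P2).

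Conversely, start from such data. Add to the poset the inputs $i$ as minimal elements and the outputs $j$ as maximal elements, with uncut rectangles $\{i\}\times[q]$ and $[p]\times\{j\}$. Declare $i\prec x$ and $x\prec j$ when the rectangles meet. By (P1), this is a partial order, and (P1) and (P2) still hold. The interval from $i$ to $j$ consists of the elements whose rectangle contains $(i,j)$, so it is a chain. Take the covering relations as strands. There is then exactly one path from $i$ to $j$. For a box or an input $x$, the intervals $J_y$, where $y$ covers $x$, form a partition of $J_x$, and each of them lies in one part of $J_x$. This determines the exits and the order of the strands leaving $x$. The entries are treated dually. We get a plaid with the given data. Finally, the uniqueness of paths forces the strands of any plaid to be the covering relations, so the two constructions are inverse to each other.
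\end{proo}

\subsection{The operad of plaids}\label{PlOperad}

Plaids are stable under substitution, by their definition. Proposition~\ref{Basis} shows that $w\circ_bv$ is obtained by stretching $v$ over $R_b$: the column $r$ of $v$ becomes $I_b^r$ and its row $s$ becomes $J_b^s$. A box of $v$ is comparable with a box $a\neq b$ of $w$ when their rectangles meet, and it is then placed as $b$ was with respect to $a$.

The cofaces are plaids. Therefore the natural operations whose components are linear combinations of plaids form a dg suboperad $\Pl\subset\Nat$.

\begin{Exs}$ $
\begin{itemize}
\item Let $f\in C^{1,2}$ and $g\in C^{2,1}$. In the $2\times2$ grid, put $f$ on the first column and $g$ on the first row. This plaid is $(a,b)\mapsto\sum g(f(a)',b_{(1)})\ot f(a)''\,b_{(2)}$, where $f(a)=\sum f(a)'\ot f(a)''$.
\item Let $u(f_1,f_2)$ be the plaid whose two rectangles are the diagonal blocks of the grid $[p_1+p_2]\times[q_1+q_2]$, all the parts being singletons. Define the \emph{cup product} by
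$$f_1\cup f_2:=(-1)^{q_1p_2}u(f_1,f_2).$$
One has $\delta'_iu(f_1,f_2)=u(\delta'_if_1,f_2)$ for $i\le p_1$, $\delta'_iu(f_1,f_2)=u(f_1,\delta'_{i-p_1}f_2)$ for $i>p_1$, and $u(\delta'_{p_1+1}f_1,f_2)=u(f_1,\delta'_0f_2)$. The same holds for $\delta''$. It follows that $\cup$ is a cocycle of degree $0$ in $\Pl(2)$. It is associative.
\end{itemize}
\end{Exs}

\section{Reduction of natural operations to plaids}

We now prove that the inclusion $\Pl\subset\Nat$ is a quasi-isomorphism. We use first the differential of the arguments of an operation, and then the differential of its value.

\subsection{Biderivations}\label{Bider}

Fix $n$ and $(p,q)$. Let $L^{p,q}$ be the free module on all the diagrams with $n$ boxes, $p$ inputs and $q$ outputs, graded by $-\sum_b(p_b+q_b)$. Precomposition with $d_{C^{\ot n}}$ makes it a complex, which lies in degrees $\le-2n$. The complex $\Nat(n)$ is the product totalization of the $L^{p,q}$.

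The \emph{skeleton} of a diagram is obtained by forgetting how the ordered sets of strands entering and leaving each box are cut into entries and exits. It determines the shadow. For a plaid, it also determines the rectangles and the order $\prec$. A diagram is \emph{thin} if exactly one strand enters and exactly one strand leaves each box. Thin diagrams have the top degree $-2n$.

\begin{lem}\label{Thin}
The cohomology of $L^{p,q}$ is concentrated in degree $-2n$, and the thin diagrams form a basis of it. The same holds for any subcomplex spanned by all the diagrams whose skeleton belongs to a given set.
\end{lem}

\begin{proo}
Let $\omega(\Gamma)$ be the number of pairs made of a path of $\Gamma$ and a box on this path. Precomposition with an inner coface merges two consecutive entries, or two consecutive exits, of a box. It preserves the skeleton and $\omega$. Precomposition with an outer coface at the box $b$ does not change the set of paths, by Proposition~\ref{Basis}. But the paths which used one extreme entry or exit of $b$ no longer cross $b$. There is at least one such path, so $\omega$ decreases strictly.

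Filter by $\omega\ge0$. The associated graded complex is a direct sum over skeletons. Each summand is a tensor product with two factors for each box, one for the entering strands and one for the leaving strands. The factor attached to $m$ ordered strands is spanned by the subsets of the $m-1$ places where they can be cut, and its differential is the alternating sum of the deletions of one cut. It is the augmented chain complex of a simplex with $m-1$ vertices. It is contractible for $m\ge2$ and equal to $k$ for $m=1$. Hence the quotient by the span of the thin diagrams is acyclic.
\end{proo}

Put $G^{p,q}:=H^{-2n}(L^{p,q})$, and place it in degree $p+q-2n$ in the total complex $\Tot\,G$. Keeping only the components whose arguments lie in $C^{1,1}$ defines a morphism of complexes
$$\rho\ :\ \Nat(n)\longrightarrow\Tot\,G.$$

\begin{cor}\label{Rho}
The map $\rho$ is a quasi-isomorphism. The same holds for any family of subcomplexes as in Lemma~\ref{Thin} which is stable under the cofaces.
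\end{cor}

\begin{proo}
Filter both sides by $p+q\ge s$. By Lemma~\ref{Thin}, $\rho$ is a quasi-isomorphism on the graded pieces, hence on the quotients by the terms of the filtration. Both sides are the limits of these towers of surjections.
\end{proo}

The boundaries in degree $-2n$ express that every box is a \emph{biderivation}, that is, both a derivation and a coderivation. This describes the cofaces of $G$. Let $A=k\langle D_1,\dots,D_n\rangle$ be the tensor bialgebra with primitive generators. A thin diagram is a diagram $g$ without boxes, its shadow, whose strands are labelled by words of $A$, each letter being used once in all. The cofaces $\delta'_i$ act as follows, and the $\delta''_j$ act dually.
\begin{itemize}
\item For $i\in[p]$, $\delta'_i$ doubles the input $i$. Each strand leaving it is replaced by two strands which are adjacent at their target, and its label is replaced by its coproduct in $A$.
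\item The coface $\delta'_0$ adds a first input. This input has one strand, labelled by $1$, to each output in increasing order, and these strands come first at their targets. The same holds for $\delta'_{p+1}$, with ``last'' instead of ``first''.
\end{itemize}

\subsection{Contraction of the other shadows}

Fix $q$ and write $\delta_i$ for $\delta'_i$. For $p\ge0$, let $X^p$ be the set of diagrams without boxes, with $p$ inputs and $q$ outputs, where inputs and outputs are now allowed to be \emph{bare}, that is, to carry no strand. The rules above define cofaces on $X^\bullet$. Let $\sigma_i$ erase the input $i+1$ and its strands; this amounts to inserting a unit. Then $X^\bullet$ is a cosimplicial set, and $X^0$ is a point. The labelled elements of $X^p$ span a cosimplicial module $\widehat G^{p,q}\supset G^{p,q}$, in which $\sigma_i$ applies the counit of $A$ to the labels of the erased strands.

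For $p\ge1$ and $g\in X^p$, put
$$S(g):=\{\,i\in\{0,\dots,p\}\ |\ g\notin\delta_i(X^{p-1})\,\}.$$

\begin{lem}\label{Support}
The set $S(\delta_ig)$ is the image of $S(g)$ under the increasing injection which omits $i$. Moreover, $S(e_{p,q})$ is empty, and $S(g)$ has at least two elements when $g\neq e_{p,q}$.
\end{lem}

\begin{proo}
Suppose that $\delta_ig=\delta_jh$, with $j<i$ and $g,h\in X^p$. We claim that $g=\delta_jg'$ and $h=\delta_{i-1}g'$ for some $g'$. If $j<i-1$, applying $\sigma_{i-1}$ gives $g=\delta_j\sigma_{i-2}h$. If $j=i-1$, applying $\sigma_j$ gives $g=h$. Then applying $\sigma_i$ gives $g=\delta_j\sigma_jg$ if $i\le p$, and applying $\sigma_{j-1}$ gives $g=\delta_j\sigma_{j-1}g$ if $j\ge1$. One of these two cases occurs, since $p\ge1$. Thus $g=\delta_jg'$, and $h=\delta_{i-1}g'$ because $\delta_j$ is injective. This claim and the identity $\delta_i\delta_j=\delta_j\delta_{i-1}$ prove the first assertion.

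The element $e_{p,q}$ is in the image of every coface. If $S(g)$ has at most one element, then $g=\delta_ig'$ for some $i$. Either $g'$ is the point of $X^0$, or $S(g')$ has at most one element. By induction, $g=e_{p,q}$.
\end{proo}

Hence the bicomplex $G$ splits as $G_e\oplus G_\perp$, where $G_e$ is spanned by the thin plaids and $G_\perp$ by the other thin diagrams.

\begin{pro}\label{Contraction}
For every $q$, the complex $(G_\perp^{\bullet,q},d')$ is contractible.
\end{pro}

\begin{proo}
Let $x$ be a thin diagram with shadow $g\neq e_{p,q}$, and let $s<t$ be the two smallest elements of $S(g)$. Put
$$h(x):=\begin{cases}(-1)^{s+1}\sigma_sx&\text{if } t\ge s+2,\\ 0&\text{if } t=s+1.\end{cases}$$
In the first case, $g=\delta_{s+1}\sigma_sg$ and $\delta_{s+1}$ is an inner coface. So $\sigma_sg$ has no bare port and differs from $e_{p-1,q}$. Thus $h$ preserves $G_\perp$.

By Lemma~\ref{Support}, the pair attached to $\delta_ig$ is $(s+1,t+1)$ for $i\le s$, it is $(s,t+1)$ for $s<i\le t$, and it is $(s,t)$ for $i>t$. If $t=s+1$, only $i=s+1$ contributes to $hd'x$, and $hd'x=\sigma_s\delta_{s+1}x=x$. If $t\ge s+2$, the cosimplicial identities give
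$$hd'x=\sum_{i\le s}(-1)^{i+s}\sigma_{s+1}\delta_ix+x+\sum_{i\ge s+2}(-1)^{i+s+1}\sigma_s\delta_ix=x+(-1)^sd'\sigma_sx.$$
In both cases, $hd'x+d'hx=x$.
\end{proo}

\begin{thm}\label{Reduction}
The inclusion $\Pl\to\Nat$ is a quasi-isomorphism of dg operads. The complex $\Nat(0)$ is acyclic.
\end{thm}

\begin{proo}
By Corollary~\ref{Rho}, it is enough to consider the inclusion $\Tot\,G_e\to\Tot\,G$. Its cokernel is the total complex of a first quadrant bicomplex with exact rows, by Proposition~\ref{Contraction}. This also applies to $n=0$. In that case $G_e^{p,q}=k\,e_{p,q}$, and $d'e_{p,q}$ is $e_{p+1,q}$ for $p$ odd and $0$ for $p$ even. So the rows of $G_e$ are exact too.
\end{proo}

\section{Plaids and little cubes}

In this section, we show that $\Pl$ is an $E_3$-operad and we draw the consequences.

\subsection{Complete graphs}

An element of $\K_3(n)$ gives to each edge of the complete graph on $[n]$ an orientation and a weight in $\{1,2,3\}$, in such a way that no oriented cycle has constant weight. One puts $\kappa\le\kappa'$ if each edge has either the same weight and orientation in $\kappa$ and $\kappa'$, or a strictly smaller weight in $\kappa$. The graph $\kappa\circ_b\kappa'$ is obtained by inserting $\kappa'$ at the vertex $b$; the edges from a vertex $a\neq b$ to the new vertices copy the edge between $a$ and $b$. This defines an operad of finite posets.

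\begin{thm}[{\cite[Section 4]{BFV}; see also \cite{BB,BeM}}]\label{BFV}
The realization of the nerve of $\K_3$ is related to the little $3$-cubes operad by a zigzag of weak equivalences of operads.
\end{thm}

To a plaid $w$, we attach an element $\kappa(w)\in\K_3(n)$. The edge $\{a,b\}$ has
\begin{itemize}
\item weight $1$ if $I_a\cap I_b=\emptyset$, and it is oriented by the order of $I_a$ and $I_b$;
\item weight $2$ if $I_a\cap I_b\ne\emptyset$ and $J_a\cap J_b=\emptyset$, and it is oriented by the order of $J_a$ and $J_b$;
\item weight $3$ if $R_a\cap R_b\neq\emptyset$, and it is oriented by $\prec$.
\end{itemize}
The edges of a given weight follow a partial order, so they form no cycle. Stretching a plaid does not change its edges. Replacing a rectangle by a smaller one either lowers the weight of an edge or leaves this edge unchanged. The description of substitution in Section~\ref{PlOperad} therefore gives
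\begin{equation}\label{Monotone}
\kappa(w\circ_bv)\le\kappa(w)\circ_b\kappa(v).
\end{equation}
Let $\Pl_\kappa\subset\Pl(n)$ consist of the operations which involve only plaids with $\kappa(w)\le\kappa$. By \eqref{Monotone}, applied to the cofaces, it is a subcomplex. By \eqref{Monotone} again, $\Pl_\kappa\circ_b\Pl_{\kappa'}\subset\Pl_{\kappa\circ_b\kappa'}$.

\subsection{Relation with configuration spaces}

Let $U\subset\RR^{3n}$ be the space of configurations of $n\ge1$ distinct points $(x_b,y_b,z_b)$. Define an open subset $U_\kappa\subset U$ by imposing, for each edge $a\to b$ of $\kappa$, the condition
$$\begin{cases}
x_a<x_b&\text{in weight }1,\\
x_a\neq x_b\ \text{ or }\ y_a<y_b&\text{in weight }2,\\
(x_a,y_a)\neq(x_b,y_b)\ \text{ or }\ z_a<z_b&\text{in weight }3.
\end{cases}$$

\begin{lem}\label{Cells}
There are isomorphisms $H^m(\Pl_\kappa)\cong H_{-m}(U_\kappa;k)$ and $H^m(\Pl(n))\cong H_{-m}(U;k)$, compatible with the inclusions. The spaces $U_\kappa$ are contractible. The cup product induces an isomorphism of operads $\Com\cong H^0(\Pl)$.
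\end{lem}

\begin{proo}
Since $\kappa(w)$ depends only on the skeleton of $w$, Corollary~\ref{Rho} replaces $\Pl_\kappa$ by the subcomplex of $\Tot\,G_e$ spanned by the thin plaids with $\kappa(w)\le\kappa$. A thin plaid is a map $[n]\to[p]\times[q]$ with a total order on each fiber. An inner coface distributes the boxes of a column, or of a row, between two adjacent ones in all possible ways. An outer coface adds an empty column or row. Together with the codegeneracies, which erase an empty column or row and are zero on a non-empty one, this is a bicosimplicial module, vanishing for $pq=0$. We pass to its normalization. It is spanned by the thin plaids without empty column or row. Its differential splits the column $i$ into two non-empty columns, with the sign $(-1)^i$, or the row $j$ into two non-empty rows, with the sign $(-1)^{p+j}$.

Let $X_1<\dots<X_p$ and $Y_1<\dots<Y_q$ be the distinct values of the $x_b$ and of the $y_b$ in a configuration. Put $b$ on the square $(i,j)$ when $(x_b,y_b)=(X_i,Y_j)$, and order each fiber by $z$. This gives a thin plaid $w$ without empty column or row. The configurations which give $w$ form a convex cell of dimension $p+q+n$. We orient it by the coordinates $(X_1,\dots,X_p,Y_1,\dots,Y_q,z_1,\dots,z_n)$. The space $U_\kappa$ is the union of the cells with $\kappa(w)\le\kappa$. The union of the cells of dimension at most $r$ is closed, so the cellular cochains compute cohomology with compact supports. In $U$, the faces of codimension one of a cell lie on the walls $X_i=X_{i+1}$ and $Y_j=Y_{j+1}$. They are obtained by merging two columns or two rows and shuffling the orders. Up to a global sign, the incidence numbers are $(-1)^i$ and $(-1)^{p+j}$. We recognize the normalized complex. Poincar\'e duality gives
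$$H^m(\Pl_\kappa)\cong H_c^{m+3n}(U_\kappa;k)\cong H_{-m}(U_\kappa;k).$$
The same argument applies to $\Pl(n)$ and $U$, and the inclusions correspond to extension by zero.

Choose $x^0,y^0,z^0\in\RR^n$ which increase strictly along the edges of weight $1$, $2$ and $3$ respectively. Move $z$ linearly to $z^0$, then $y$ to $y^0$, and then $x$ to $x^0$. At each stage, the conditions of the corresponding weight are convex in the moving variable, those of lower weight do not involve it, and those of higher weight hold automatically. This contracts $U_\kappa$.

Finally, $U$ is connected. The map $\rho$ sends the iterated cup product to a single cell of top dimension, up to sign. So this product generates $H^0(\Pl(n))\cong k$. For $n=2$, the product and its opposite give, with the same sign, the cells oriented by $(x_1,x_2,y_1,y_2,z_1,z_2)$ and by $(x_2,x_1,y_2,y_1,z_1,z_2)$. These orientations agree. Hence $\cup$ is commutative in $H^0(\Pl)$, and the last assertion follows.
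\end{proo}

\subsection{The homotopy type of natural operations}

\begin{thm}\label{Main}
Over any commutative ring, the operad $\Pl$ of plaids and the operad $\Nat$ of all natural operations on the Gerstenhaber--Schack complex are $E_3$-operads.
\end{thm}

\begin{proo}
Let $\tau\Pl_\kappa\subset\Pl_\kappa$ be the subcomplex made of the elements of negative degree and of the cocycles of degree $0$. These subcomplexes are compatible with composition. By Lemma~\ref{Cells}, both maps
$$\Pl_\kappa\longleftarrow\tau\Pl_\kappa\longrightarrow H^0(\Pl(n))=\Com(n)=k$$
are quasi-isomorphisms. The complexes $\bigoplus_{\kappa_0\le\dots\le\kappa_r}\tau\Pl_{\kappa_0}$, for $r\ge0$, form a simplicial dg operad. Its normalized total complex $\mathcal E$ is a dg operad by the shuffle map. Denoting by $N(\K_3)$ the normalized chains of the nerve, we have morphisms of dg operads
$$N(\K_3)\longleftarrow\mathcal E\longrightarrow\Pl.$$
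Since $\K_3(n)$ is finite, $\mathcal E(n)$ is a finite direct sum over the chains $\kappa_0<\dots<\kappa_r$. So the left map is a quasi-isomorphism. For the same reason, we may replace $\tau\Pl_\kappa$ by $\Pl_\kappa$ to study the right map. In each degree $m$, consider the bounded complex
$$\cdots\longrightarrow\bigoplus_{\kappa_0<\kappa_1}\Pl^m_{\kappa_0}\longrightarrow\bigoplus_{\kappa_0}\Pl^m_{\kappa_0}\longrightarrow\Pl(n)^m\longrightarrow0.$$
It is the product over the types, and the sum over the plaids $w$ of each type, of the augmented chain complexes of the posets $\{\kappa\ge\kappa(w)\}$. These posets have a least element, so the complex is exact. Hence the right map is a quasi-isomorphism. We conclude by Theorems~\ref{BFV} and~\ref{Reduction}.
\end{proo}

\begin{Rq}
A natural action of a dg operad $\mathcal O$ on the Gerstenhaber--Schack complex is a morphism $\mathcal O\to\Nat$. In the homotopy category of dg operads, it is therefore the restriction of the action of the little $3$-cubes along a unique morphism. This applies, after suspension, to the $L_\infty$-structures of \cite{Ma3,MV}.
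\end{Rq}

\subsection{Units and counits}\label{SecUnital}

For a bialgebra with unit and counit, one uses the subcomplex of \emph{normalized} cochains, which vanish when a unit is put in an entry or a counit on an exit. Let $\Nat^u$ be the operad of natural operations on this subcomplex, where the formulas may now contain the unit and the counit.

\begin{thm}\label{Unital}
The operad $\Nat^u$ is an $E_3$-operad.
\end{thm}

\begin{proo}
By Appendix~\ref{Normal}, the natural maps with normalized arguments have a basis made of the diagrams in which inputs and outputs may be bare, but entries and exits may not. For $n\ge1$, they form a bicosimplicial complex $\widehat L^{p,q}$ which vanishes for $pq=0$. Its normalized product totalization is $\Nat^u(n)$. The plaids span a bicosimplicial subcomplex, since a codegeneracy sends a plaid to a plaid or to zero.

Every strand still lies on a path. So the proofs of Lemma~\ref{Thin}, Corollary~\ref{Rho} and Proposition~\ref{Contraction} apply without change, with $\widehat G$ in place of $G$. Hence $\Pl(n)$ is quasi-isomorphic, by inclusion, to the product totalization of $\widehat L$. Let $\Pl^u\subset\Pl$ be the intersection of the kernels of the codegeneracies. The inclusion of the normalized complex is a natural homotopy equivalence, so it remains one after product totalization. Thus $\Pl\leftarrow\Pl^u\to\Nat^u$ are quasi-isomorphisms. In both $\Pl$ and $\Nat^u$, the elements of $\Pl^u$ are composed by substitution of plaids. So $\Pl^u$ is a suboperad of both.
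\end{proo}

\subsection{Cohomology operations}

\begin{cor}\label{Cohomology}
The operad $H^\bullet(\Nat)$ is the operad of Poisson algebras with a product of degree $0$, the cup product, and a bracket of degree $-2$. Every non-zero element of $H^\bullet(\Nat)$ acts non-trivially on the Gerstenhaber--Schack cohomology of some bialgebra.
\end{cor}

\begin{proo}
The first assertion follows from Theorem~\ref{Main} and from F.~Cohen's computation of the homology of the little cubes \cite{Co}. A basis in arity $n$ is given by the unordered products $\ell_1\cdots\ell_m$ of Lie monomials $[\dots[D_{b_1},D_{b_2}],\dots,D_{b_r}]$, where $b_1$ is the least index of the monomial and each letter is used once.

The module $H^{-2}(\Nat(2))$ consists of the cocycles of $G_e^{1,1}$. These are the primitive multilinear elements of $A$, that is, the multiples of $D_1D_2-D_2D_1$. So we can normalize the bracket to be the commutator on biderivations.

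Let $V=\bigoplus_{r=1}^nAv_r$ be a free $A$-module, and let $B$ be the symmetric algebra on $V$ over $k$, with $V$ primitive. Multiplication by $D_b$ on $V$ extends to a biderivation of $B$. On these $n$ cocycles, the operation $\ell_1\cdots\ell_m$ takes the value $\ell_1\cup\dots\cup\ell_m\in C^{m,m}(B)$. Let $\xi_1,\dots,\xi_m$ be linear forms on $A$. View $\xi_r$ as a form on $B$ through the projection onto $Av_r$. For a cochain $f$ of degree $2m$, put
$$\lambda(f):=\sum_{\pi,\pi'\in\mathbb S_m}\mathrm{sgn}(\pi\pi')\,(\xi_{\pi'(1)}\ot\dots\ot\xi_{\pi'(m)})\,f^{m,m}(v_{\pi(1)},\dots,v_{\pi(m)}).$$
As $B$ is commutative and cocommutative, the two antisymmetrizations kill the images of $d'$ and $d''$. So $\lambda$ is defined on cohomology. Since $\ell_i(1)=0$, we find
$$\lambda(\ell_1\cup\dots\cup\ell_m)=\pm\sum_\pi\prod_i\xi_{\pi(i)}(\ell_i).$$
The coefficients of the words $D_{b_1}\cdots D_{b_r}$, with $b_1$ least, are dual to our Lie monomials. Choosing the $\xi_r$ among them, $\lambda$ extracts the coefficient of any given basis element.
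\end{proo}

\section{Deligne's conjecture for bimonoids}

The formula attached to a diagram uses permutations. In this section, we evaluate plaids in another way, column by column, which does not need them. All categories and functors are $k$-linear, and monoidal products are $k$-bilinear. We omit the associativity and unit constraints.

\subsection{Bimonads}

A \emph{bimonad} on a monoidal category $(\mathcal C,\ot)$ is an opmonoidal monad $T$ \cite{Mo}. We only use the fact that $\ot$ lifts to the category of $T$-modules. Denote by $\eta$ the unit of $T$ and by $\alpha:TM\to M$ the action on a module. An object $TZ$ is always given its free module structure.

\begin{dei}[Cochains of a bimonad]
An element of $C^{p,q}(T)$ is a family of morphisms of $\mathcal C$
$$F_{Y_1,\dots,Y_q}\ :\ T^p(Y_1\ot\dots\ot Y_q)\longrightarrow Y_1\ot\dots\ot Y_q,$$
indexed by modules $Y_1,\dots,Y_q$ and natural for morphisms of modules.
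\end{dei}

A \emph{string} consists of modules $M_0,\dots,M_{p+1}$ and morphisms $u_c:M_c\to M_{c+1}$ of $\mathcal C$, which need not be morphisms of modules. Put $\theta_0:=\Id$ and $\theta_{c+1}:=\alpha\,T(u_c\theta_c)$. Then $\theta_c:T^cM_0\to M_c$ is a morphism of modules, and
\begin{equation}\label{Theta}
\theta_{c+1}\,\eta=u_c\,\theta_c.
\end{equation}
The \emph{value} of the string is $u_p\theta_p:T^pM_0\to M_{p+1}$. A \emph{morphism of strings} is a family of morphisms of modules $\psi_c:M_c\to M'_c$ which commute with the $u_c$. By induction, $\theta'_c\,T^c\psi_0=\psi_c\theta_c$. So $T^p\psi_0$ and $\psi_{p+1}$ intertwine the two values.

\subsection{The string of a plaid}

Let $w$ be a plaid, let $F_b\in C^{p_b,q_b}(T)$, and let $Y_1,\dots,Y_q$ be modules. For $0\le c\le p+1$, define a module $M_c$ as follows. Start from the word $Y_1\ot\dots\ot Y_q$. For each box $b$ with $c\in I_b^r$, enclose the letters indexed by $J_b$ in a bracket $T^r(-)$. If $a\prec b$, the bracket of $b$ is put inside that of $a$. This makes sense by (P1) and (P2). Note that $M_0=M_{p+1}=Y_1\ot\dots\ot Y_q$. By (P1), the content of the bracket of $b$ has the form
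$$Z_b=Z_b^1\ot\dots\ot Z_b^{q_b},$$
where $Z_b^s$ involves the letters of $J_b^s$, and it does not depend on $c\in I_b$.

Between the columns $c$ and $c+1$, we say that $b$ \emph{closes} if $c=\max I_b$, that it \emph{opens} if $c+1=\min I_b$, that it \emph{advances} if $c$ and $c+1$ lie in consecutive parts of $I_b$, and that it \emph{rests} if they lie in the same part. By (P1), if a box advances or rests, all the boxes inside it rest. Hence, in $M_c$, the brackets around a closing or advancing bracket are closing. In $M_{c+1}$, the brackets around an opening or advancing bracket are opening. We define $u_c:M_c\to M_{c+1}$ by the following \emph{moves}.
\begin{enumerate}
\item Remove the closing brackets, from the outside inwards, by $F_b:T^{p_b}Z_b\to Z_b$.
\item Apply $\eta:T^rZ_b\to T(T^rZ_b)$ to the advancing brackets.
\item Insert the opening brackets, from the inside outwards, by $\eta:Z_b\to TZ_b$.
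\end{enumerate}
Each move is applied to a tensor factor which, at that moment, lies in no other bracket. Moves on disjoint factors commute, so $u_c$ is well defined. Let $w(F_1,\dots,F_n)$ be the value of this string. It is natural in the $Y_j$ and multilinear in the $F_b$.

\begin{pro}\label{Action}
This construction is an action of the colored operad of plaids on the $C^{p,q}(T)$.
\end{pro}

\begin{proo}
It does not depend on the numbering of the boxes. For the identity plaid, $M_c=T^cM_0$ and $\theta_c=\Id$ for $c\le p$, so the value is $F$.

Let $w'=w\circ_bv$, and take for $F_b$ the cochain defined by $v$. Let $(N_r,t_r)$ be the string of $v$ on the modules $Z_b^1,\dots,Z_b^{q_b}$, with its maps $\theta_r:T^rZ_b\to N_r$. We compare the strings $(M_c,u_c)$ and $(M'_c,u'_c)$ of $w$ and $w'$. By the description of substitution, $M'_c$ is obtained from $M_c$ by replacing $T^rZ_b$ by $N_r$ when $c\in I_b^r$, and $M'_c=M_c$ when $c\notin I_b$. The brackets coming from $v$ lie inside those which enclose $b$, and they are not enclosed in those inside $b$. Therefore $u'_c$ is obtained from $u_c$ by replacing the move of $b$, if there is one, by $t_0$ when $b$ opens, by $t_r$ when $b$ advances from $I_b^r$ to $I_b^{r+1}$, and by $t_{p_b}$ when $b$ closes.

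Let $\psi_c:M_c\to M'_c$ be the morphism of modules induced by $\theta_r$ for $c\in I_b^r$, and the identity for $c\notin I_b$. We check that these maps commute with each move. For the move of $b$, this is \eqref{Theta} or the equality $F_b=t_{p_b}\theta_{p_b}$. If $a\prec b$, the bracket of $b$ lies in a single factor $Z_a^s$, and we use the naturality of $\eta$, or that of $F_a$ for morphisms of modules. A box inside $b$ moves only while the bracket of $b$ is absent. The other moves act on disjoint factors. So $\psi$ is a morphism of strings with $\psi_0=\psi_{p+1}=\Id$, and the two values agree.
\end{proo}

The plaids $\delta'_i$ and $\delta''_j$ now define the differential of the \emph{Gerstenhaber--Schack complex} $C(T):=\bigoplus_{p,q\ge1}C^{p,q}(T)$. The $\delta'_i$ are the cofaces of the bar construction of the monad: $\delta'_0F=F\,T^p\alpha$, the inner ones use the product of $T$, and $\delta'_{p+1}F=\alpha\,TF$. The inner $\delta''_j$ evaluate $F$ on $Y_j\ot Y_{j+1}$. The outer ones apply $F$ to all the factors except an extreme one, on which $T^p$ acts.

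\begin{thm}\label{Bimonad}
For every bimonad $T$, the complex $C(T)$ is an algebra over the $E_3$-operad $\Pl$.
\end{thm}

\begin{proo}
Totalize the action of Proposition~\ref{Action} and apply Theorem~\ref{Main}.
\end{proo}

\subsection{Bimonoids in $2$-monoidal categories}

We take $2$-monoidal categories in the sense of M.~Aguiar and S.~Mahajan \cite[Chapter 6]{AM}; they are also called duoidal. They are the lax $2$-monoidal categories $(\mathcal A,\bt,\ot)$ of \cite{V} in which the interchange law
$$\varphi\ :\ (X\ot X')\bt(Y\ot Y')\longrightarrow(X\bt Y)\ot(X'\bt Y')$$
is compatible with the associativity and the units of both products. A \emph{bimonoid} $B$ is a $\ot$-comonoid in $\bt$-monoids. Then $B^{\ot q}$ is a $\bt$-monoid and $B^{\bt p}$ is a $\ot$-comonoid. The formulas of Section~\ref{GSdef}, with $\bt$ between the arguments, define a complex
$$C(B):=\bigoplus_{p,q\ge1}\Hom_{\mathcal A}(B^{\bt p},B^{\ot q}).$$

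The functor $T:=-\bt B$ is a bimonad on $(\mathcal A,\ot)$ \cite{BS}, whose modules are the right $B$-modules. For modules $Y_j$, the monoid $B^{\ot q}$ acts on $Y:=Y_1\ot\dots\ot Y_q$ by $\beta:=(\alpha\ot\dots\ot\alpha)\varphi$, and $B$ acts through $\Delta^{(q)}$. Here $\varphi$ also denotes the iterated interchange law. To $f\in C^{p,q}(B)$, we attach
$$\widetilde f:=\beta\,(Y\bt f)\in C^{p,q}(T).$$
The descriptions of the cofaces show that $f\mapsto\widetilde f$ commutes with them.

Call $F\in C^{p,q}(T)$ \emph{strong} if, for all objects $X_j$ and all modules $Y_j$, one has
$$F_{X_1\bt Y_1,\dots,X_q\bt Y_q}\;T^p\varphi=\varphi\;(X\bt F_{Y_1,\dots,Y_q}),\qquad\text{where }X:=X_1\ot\dots\ot X_q.$$

\begin{lem}\label{Strong}
The map $f\mapsto\widetilde f$ is a bijection onto the strong cochains. Strong cochains are stable under the action of plaids.
\end{lem}

\begin{proo}
The map $\varphi:X\bt Y\to\bigotimes_j(X_j\bt Y_j)$ is a morphism of right $B^{\ot q}$-modules, so $\widetilde f$ is strong. Let $\iota$ be the unit of the monoid $B^{\ot q}$. The formula $f=\widetilde f_{B,\dots,B}\,(\iota\bt B^{\bt p})$ proves injectivity. Now let $F$ be strong. Apply the definition to the objects $Y_j$ and the modules $B$, and use naturality for the actions $Y_j\bt B\to Y_j$. We get
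$$F_{Y_1,\dots,Y_q}\;T^p\beta=\beta\;(Y\bt F_{B,\dots,B}).$$
Precomposing with $Y\bt\iota\bt B^{\bt p}$ gives $F=\widetilde f$, where $f:=F_{B,\dots,B}\,(\iota\bt B^{\bt p})$.

Let $w$ be a plaid and let the $F_b$ be strong. For a bracketed word $E$ on an interval $J$ of rows, put $X_J:=\bigotimes_{j\in J}X_j$. Define a morphism of modules
$$s_E\ :\ X_J\bt E(Y_j)\longrightarrow E(X_j\bt Y_j)$$
by induction. It is the identity for a letter, $s_{E\ot E'}:=(s_E\ot s_{E'})\varphi$, and $s_{TE}:=Ts_E$. This is unambiguous because $\varphi$ is compatible with the associativity of $\ot$. These maps commute with the moves. Indeed, by naturality of $\varphi$, it is enough to look at the factor which moves. For $\eta$, the claim is the naturality of $\eta$. For $F_b$, write $s_{Z_b}=(s_{Z_b^1}\ot\dots\ot s_{Z_b^{q_b}})\varphi$ and use that $F_b$ is natural and strong.

We obtain a morphism from the string $X\bt M_c(Y_j)$ to the string $M_c(X_j\bt Y_j)$, equal to $\varphi$ at both ends. The value of the first string is $X\bt w(F_1,\dots,F_n)$. Hence $w(F_1,\dots,F_n)$ is strong.
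\end{proo}

\begin{thm}\label{Bimonoid}
For every bimonoid $B$ in a $k$-linear $2$-monoidal category, the complex $C(B)$ is an algebra over the $E_3$-operad $\Pl$.
\end{thm}

\begin{proo}
By Lemma~\ref{Strong}, it is a subalgebra of the $\Pl$-algebra $C(-\bt B)$ of Theorem~\ref{Bimonad}.
\end{proo}

\begin{Exs}$ $
\begin{itemize}
\item For $k$-modules, we recover the action of $\Pl\subset\Nat$. Indeed, the value of a plaid $w$ is then a monomial in the structure maps and the $f_b$. Its shadow is $e_{p,q}$ by Proposition~\ref{Action}, and its path from $c$ to $j$ crosses the brackets around $Y_j$ in $M_c$ from the outside inwards. So this monomial is $w$.
\item A braided monoidal category is $2$-monoidal, with $\bt=\ot$. Theorem~\ref{Bimonoid} therefore covers braided bialgebras, such as Nichols algebras and the positive parts of quantum groups. It also covers the bimonoids in linear species of \cite{AM}.
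\item A bialgebroid over an algebra $R$ defines a bimonad on $R$-bimodules \cite{Sz}, to which Theorem~\ref{Bimonad} applies.
\end{itemize}
\end{Exs}

\begin{Rq}
The Hopf operads of \cite{V} are not covered by Theorem~\ref{Bimonoid}, because the composition product of $\mathbb S$-modules is not linear in its second variable.
\end{Rq}

\appendix

\section{Normal forms}\label{Normal}

This appendix proves Proposition~\ref{Basis} and the unital variant used in Theorem~\ref{Unital}.

The relations of bialgebras are equalities between monomials. So our props have a basis made of classes of directed acyclic graphs, with vertices $\mu$, $\Delta$, $f_b$, and possibly units and counits, modulo these relations.

Consider first a graph without boxes. Attach to it the diagram whose strands are its directed paths from inputs to outputs. Two paths from the same input are compared at the vertex $\Delta$ where they first part, and dually at an output. For bialgebras with unit and counit, this is a bijection between classes of graphs and diagrams without boxes in which bare ports are allowed \cite{Pi,La}. Without units and counits, the three remaining relations still preserve the diagram, and they bring any graph to the standard form made of coproducts, a permutation and products. So the classes correspond to the diagrams without bare ports.

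Now cut the boxes out of a graph. This identifies graphs with boxes and those graphs without boxes, from the sources to the targets, whose reachability relation creates no cycle through the boxes. On each side of each relation, every input is joined to every output by a directed path. This has two consequences. First, the relations preserve reachability from sources to targets. Second, in an acyclic graph, no directed path can leave an occurrence of one side of a relation and come back to it. So a relation can be applied in the presence of the boxes exactly when it can be applied in the cut graph. Hence the classes of graphs with boxes are the diagrams. This proves (1).

The paths of a diagram are the directed paths from inputs to outputs in any graph which represents it, and they use the same entries and exits. Substitution of graphs then gives (2). When $f_b$ is replaced by $\Delta^{(q_b)}\mu^{(p_b)}$, two paths which part inside this subgraph are compared by their exits. This gives (3).

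Finally, in the unital case, a class contains a graph with a unit in an entry or a counit on an exit if and only if its diagram has a bare entry or exit. These are the classes which are set to zero when the $f_b$ are normalized.

\end{document}
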